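\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathcal B}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\oD}{\overline D}

\begin{document}
\title{The exact rate of decrease of deficiencies of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A positive sequence $\{\delta_n\}$ is majorized, up to a constant factor, by deficiencies of an entire function of finite order if and only if $\sum\delta_n^\alpha<\infty$. Here $\alpha$ is the root of $B(1+\alpha)=2\alpha$, and $B$ is the universal integral means spectrum of bounded univalent functions.
\end{abstract}
\maketitle

\section{Introduction}

For an entire function $f$ and $a\in\C$, let
$$\delta(a,f)=\liminf_{r\to\infty}\frac{m(r,a,f)}{T(r,f)}$$
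be the Nevanlinna deficiency. The positive deficiencies form a summable sequence $\{\delta_n\}$, and we ask how slowly it can decrease when $f$ has finite order. Arakelyan \cite{A} showed in 1966 that the sequence can be infinite, and conjectured that $\sum 1/\log(1/\delta_n)<\infty$.

Weitsman \cite{W} proved that $\sum\delta_n^{1/3}<\infty$ for all meromorphic functions of finite order, and in that class the exponent cannot be lowered (see \cite{E1}). For entire functions Lewis and Wu \cite{LW} lowered it to $1/3-2^{-264}$. In the opposite direction, Eremenko \cite{E2} disproved Arakelyan's conjecture by an example with $\delta_n\ge c^{-n}$, and asked whether
\begin{equation}\label{question}
\sum\frac1{\log^{1+\epsilon}(1/\delta_n)}<\infty
\end{equation}
holds for every $\epsilon>0$. The exact rate of decrease is listed as unknown in \cite[Update 1.6]{HL}.

We find this rate in terms of the universal integral means spectrum
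$$B(t)=\sup_g\ \limsup_{r\to1}\frac{\log\int_0^{2\pi}|g'(re^{i\theta})|^t\,d\theta}{\log(1/(1-r))},$$
where $g$ runs over the bounded univalent functions in the unit disc $\D$. The function $B$ is convex, $B(0)=0$, $B(2)=1$ and $B(1)>0$. So there is a unique $\alpha\in(0,1)$ with
\begin{equation}\label{alpha}
B(1+\alpha)=2\alpha,
\end{equation}
and $\alpha\le1/3$ because $B(1)\le1/2$.

\begin{theorem}
For a sequence of positive numbers $\delta_n$ the following are equivalent.

{\bf A.} There are an entire function $f$ of finite order, distinct $a_n\in\C$ and $c>0$ such that $\delta(a_n,f)\ge c\delta_n$ for all $n$.

{\bf B.} $\sum\delta_n^\alpha<\infty$.

\noindent More precisely:

{\rm(i)} every nonconstant entire function of lower order $\lambda<\infty$ satisfies
$$\sum_{a\in\C}\delta(a,f)^\alpha\le C(\lambda);$$

{\rm(ii)} if $\rho>1/2$, the $a_n\in\C$ are distinct and $\sum\delta_n^\alpha\le1$, then some entire function of order $\rho$ satisfies $\delta(a_n,f)\ge c(\rho)\delta_n$ for all $n$, where $c(\rho)>0$.
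\end{theorem}

Thus the series converges at the critical exponent itself, and no stronger restriction on the rate exists. For example, $\delta_n\ge c\,(n\log^pn)^{-1/\alpha}$, $n\ge2$, is possible exactly when $p>1$. In particular \eqref{question} fails for every $\epsilon$.

We do not determine the numerical value of $\alpha$. The bounds $B(1)>0.23$ of Beliaev and Smirnov \cite{BS2} and $B(t)\le t^2/4$, $|t|\le2$, of Binder, Ivrii, Prause and Smirnov \cite{BIPS}, together with $B(1+\alpha)\ge(1+\alpha)B(1)$, give
$$0.129<\alpha\le3-2\sqrt2<0.172 .$$

As in \cite{E2}, the problem is reduced to one about subharmonic functions whose negative sets meet every vertical line. Besides classical tools we need one result on harmonic measure. Let $\omega$ be the harmonic measure at infinity of the complement of a nonpolar compact set, and let $D(z,r)$ denote an open disc. Then for $a\ge1$ and $t\ge0$
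\begin{equation}\label{BBJS}
\dim\Big\{z:\liminf_{r\to0}\frac{\log\omega(D(z,r))}{\log r}\le a\Big\}\le t+a\,(B(t)-t+1).
\end{equation}
This is due to Makarov \cite{M} for simply connected domains, and to Beliaev, Binder, Jones and Smirnov \cite[Corollary B and (1.4)]{BBJS}, who build on \cite{BMS}, in general.

We indicate the plan. In \S2 we remove all losses from \eqref{BBJS} by iteration, in the spirit of the fractal approximation of \cite{CJ,M}. The replacement of a piece of boundary by a disc used there goes back to Jones and Wolff \cite{JW}. This controls one scale at a time. To sum over all scales we show in \S3 that a random quasiconformal deformation inside the negative sets produces an exponential gain. Subharmonic dependence on such deformations was exploited in \cite{BMS}.

For (ii) we construct in \S4 a function that is extremal at all scales. Kaufman's Fourier method for projections \cite{K} yields the required negative sets on all vertical lines outside a thin set, and a recursive construction treats the remaining lines (\S5). In \S6 we pass to an entire function by H\"ormander's theorem, as was done for another deficiency problem in \cite{EZ}.

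{\em Remark.} The link between this problem and Littlewood's problem on spherical derivatives, noted in \cite{LW,E2}, now has an explanation. Littlewood's exponent is governed by $B(1)$, see \cite{BS1}, and deficiencies are governed by the same spectrum at $1+\alpha$.

\section{The models}

For a subharmonic function $v\ge0$, let $M(z,r)$ be its supremum over the part of $D(z,r)$ where it is defined. The letters $c,C$ denote positive constants which may change from line to line.

A {\em socket} of $v$ is a triple $(z_0,r,m)$ with $r,m>0$ such that
$$v(z)=m\log^+\frac{|z-z_0|}r\quad\text{on }\oD(z_0,2r).$$
Its {\em strength} is $rm$. A {\em model} is a subharmonic function $v\ge0$ in $\C$, equal to $\log|z|$ for $|z|\ge2$, together with finitely many sockets $(z_j,r_j,m_j)$ whose discs $\oD(z_j,2r_j)$ are disjoint and lie in $\oD(0,2)$. The Riesz mass of a model is $1$, so $\sum m_j\le1$. The {\em trivial model} is $\log^+|z|$ with the socket $(0,1,1)$.

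To {\em insert} a model $v_1$ into a socket $(z_0,r,m)$ of $v$ means to replace $v$ by $mv_1((z-z_0)/r)$ in $D(z_0,2r)$. The result is subharmonic, because $v_1-\log|z|$ is subharmonic for $|z|>1$ and vanishes for $|z|\ge2$. A socket $(z_1,r_1,m_1)$ of $v_1$ becomes $(z_0+rz_1,rr_1,mm_1)$, so strengths multiply.

\begin{lemma}\label{surgery}
Let $0\le v\le1$ be subharmonic in $D(0,2)$, and let $\oD(z_j,2r_j)\subset\D$ be finitely many disjoint discs with $M(z_j,r_j)>0$. Suppose that $v$ vanishes on a continuum of diameter at least $\epsilon r_j$ in each $\oD(z_j,r_j)$. Then there is a model with the sockets $(z_j,\sigma r_j,\sigma M(z_j,r_j))$, where $\sigma=\sigma(\epsilon)\in(0,1)$.
\end{lemma}

\begin{proof}
Rescale one of the discs $D(z_j,2r_j)$ to $\D$. Let $P$ be the Poisson integral of $v$, $p=P(0)$ and $M=M(0,1/2)$. By Harnack's inequality, $p/3\le P\le3p$ for $|z|\le1/2$, so $M\le3p$. The superharmonic function $P-v\ge0$ is at least $p/3$ on the continuum. The harmonic measure of the continuum is bounded below on $|z|=3/4$ in terms of $\epsilon$. Hence, with some $c=c(\epsilon)\le1/5$,
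$$u:=P+cp\log|z|\ge v\quad\text{for }3/4\le|z|<1 .$$
Also $u\le0$ for $|z|\le e^{-3/c}$, and $u\ge p/14$ for $|z|=3/4$. Take $\sigma\le e^{-3/c}$ so small that $6\sigma\log(2/\sigma)<1/14$. Replace $v$ by $u$ for $3/4<|z|<1$, and by
$$\max\{u,\ 2\sigma M\log^+(2|z|/\sigma)\}\quad\text{for }|z|\le3/4.$$
The result is subharmonic, lies between $0$ and $1$, and has the socket $(0,\sigma/2,2\sigma M)$.

Do this in all the discs and call the result $\tilde v$. The model is $\max\{\tilde v/2,\log|z|\}$, continued by $\log|z|$ for $|z|\ge2$.
\end{proof}

\begin{lemma}\label{one}
Every model satisfies $Z:=\sum r_j^{1+\alpha}m_j^\alpha\le1$.
\end{lemma}

\begin{proof}
Suppose that $Z>1$. Then there are at least two sockets, so all $r_j,m_j<1$. Insert the model into all its sockets and repeat indefinitely. The sockets that arise are indexed by words $w$, and $r_w,m_w$ are the corresponding products. Put $D_w=D(z_w,2r_w)$.

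The functions converge uniformly to a subharmonic $v_\infty$. It equals $\log|z|$ for $|z|\ge2$, equals $m_w\log2$ on $\partial D_w$, and vanishes on the self-similar Cantor set $Y\subset D(0,2)$ generated by the maps $z_j+r_jz$. Let $G$ be the Green function of the complement of $Y$ with pole at infinity, and let $\omega$ be its Riesz measure, which is the harmonic measure. By the maximum principle, $G\ge v_\infty$. So the Riesz formula in $D_w$, whose Green function we call $g_w$, gives
$$m_w\log2\le G(z)+\int_{D_w}g_w(z,\zeta)\,d\omega(\zeta).$$
Integrate this against the image of $\omega$ under $z\mapsto z_w+r_wz$. That measure lives on $Y$ and does not charge polar sets, and its Green potential in $D_w$ is bounded independently of $w$. Hence $\omega(D_w)\ge c\,m_w$.

Put $p_j=r_j^{1+\alpha}m_j^\alpha/Z$, $\chi=-\sum p_j\log r_j$ and $a=-\chi^{-1}\sum p_j\log m_j$. By the law of large numbers, the set in \eqref{BBJS} has full measure for the self-similar measure with weights $p_j$. Its dimension is therefore at least
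$$-\chi^{-1}\sum p_j\log p_j=1+\alpha+a\alpha+\chi^{-1}\log Z .$$
If $a\ge1$, this contradicts \eqref{BBJS} with $t=1+\alpha$. If $a<1$, it contradicts \eqref{BBJS} with $a=1$, $t=0$.
\end{proof}

Consequently, under the hypotheses of Lemma \ref{surgery},
\begin{equation}\label{weak}
\sum r_j^{1+\alpha}M(z_j,r_j)^\alpha\le C(\epsilon),\qquad\sum M(z_j,r_j)\le C(\epsilon).
\end{equation}

\section{The estimate}

In the next lemma the discs on which the maxima are taken may overlap without bound.

\begin{lemma}\label{strong}
Let $0\le v\le1$ be subharmonic in $D(0,2)$ and vanish on disjoint discs $D_j=D(z_j,r_j)$, where $D(z_j,30r_j)\subset\D$. Then
$$\sum_jw_j\le C,\qquad w_j=r_j^{1+\alpha}M(z_j,30r_j)^\alpha,$$
with an absolute constant $C$.
\end{lemma}

\begin{proof}
We may assume that the family is finite. Extend $v$ from $\D$ to $\C$ by $\max\{v,2\log|z|\}$. We use standard facts on quasiconformal maps, see \cite{AIM}. By quasisymmetry there are absolute constants $L>30$ and $\epsilon>0$ with the following property. If $\phi$ is a $3$-quasiconformal map of $\C$ and $R_j=\max_{|z-z_j|\le30r_j}|\phi(z)-\phi(z_j)|$, then
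\begin{equation}\label{qs}
\oD(\phi(z_j),\epsilon R_j)\subset\phi(D_j),\qquad\oD(\phi(z_j),2R_j)\subset\phi(D(z_j,Lr_j)).
\end{equation}

Call two indices adjacent if their discs $D(z_j,Lr_j)$ meet. Since the $D_j$ are disjoint, each index is adjacent to boundedly many others whose radii are within a factor $100L$ of its own. After splitting the family into boundedly many parts, we may assume that adjacent radii always differ by a factor greater than $100L$.

The {\em rank} of $j$ is the largest $n$ for which there is a chain $j=j_0,j_1,\dots,j_n$ with increasing radii and with consecutive indices adjacent. Indices of equal rank are not adjacent. It suffices to show that the sum of the $w_j$ of rank $n$ is at most $C(1+c)^{-n}$.

Fix $n$. Let $\phi_\tau(z)=z+O(1/z)$ be the quasiconformal map whose Beltrami coefficient equals $\tau_i$ on $D(z_i,r_i/2)$ for each $i$ of rank less than $n$, and $0$ elsewhere. Let $|\tau_i|\le1/2$. The function $v\circ\phi_\tau^{-1}$ is subharmonic, since $v$ vanishes near the support of the coefficient. It is bounded on each fixed disc uniformly in $\tau$, and $\phi_\tau(\D)\subset D(0,2)$. For $j$ of rank $n$ the map is conformal in $D_j$, so $R_j\ge r_j|\phi_\tau'(z_j)|$. By \eqref{qs}, after a fixed rescaling, \eqref{weak} applies to $v\circ\phi_\tau^{-1}$ and gives
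\begin{equation}\label{deformed}
\sum_{\operatorname{rank}j=n}w_j\,|\phi_\tau'(z_j)|^{1+\alpha}\le C .
\end{equation}

We claim that the mean of $|\phi_\tau'(z_j)|^{1+\alpha}$ over the torus $|\tau_i|=1/2$ is at least $(1+c)^n$. Fix a chain $j=j_0,\dots,j_n$; the ranks of $j_1,\dots,j_n$ are less than $n$. Since $\phi'_\tau(z_j)$ is holomorphic and zero-free in $\tau$, the mean does not increase if we set all variables outside the chain equal to $0$. We now average over $\tau_{j_1},\dots,\tau_{j_n}$, in this order.

Consider the step with $i=j_k$. The earlier variables are $0$ and the later ones are fixed. Let $\phi$ be the map with $\tau_i=0$. The larger discs of the chain do not contain $z_i$, so $\phi$ is conformal in $D(z_i,6Lr_i)$. Moreover $r_i\le|z_j-z_i|\le3Lr_i$. The first variation formula and the mean value property give
$$\frac{\partial}{\partial\tau_i}\log\phi_\tau'(z_j)\Big|_{\tau_i=0}
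=-\frac1\pi\int_{D(z_i,r_i/2)}\frac{\phi'(\zeta)^2\,dA(\zeta)}{(\phi(\zeta)-\phi(z_j))^2}
=-\frac{r_i^2\,\phi'(z_i)^2}{4(\phi(z_i)-\phi(z_j))^2}.$$
By Koebe's theorem the modulus of this is at least an absolute $c>0$. Parseval's identity for $\phi_\tau'(z_j)^{(1+\alpha)/2}$ now shows that the mean over $|\tau_i|=1/2$ is at least $(1+c)|\phi'(z_j)|^{1+\alpha}$. The claim follows, and averaging \eqref{deformed} completes the proof.
\end{proof}

\begin{proof}[Proof of {\rm(i)}]
We pass to limit functions, as in \cite{AB,E2}. Since the lower order is $\lambda$, there are $t_k\to\infty$ with $T(100t_k,f)\le100^{\lambda+1}T(t_k,f)$. Take finitely many distinct values $a_n$ and consider
$$\frac{\log|f(t_kz)-a_n|}{T(t_k,f)},\qquad|z|<50 .$$
For large $k$ these functions are bounded above by $C(\lambda)$. Their means over any fixed circle about $0$ are at least $-o(1)$. So a subsequence converges in $L^1_{\rm loc}$ to subharmonic functions $u_n$ with $u_n(0)\ge0$. The function $v=u_n^+$ does not depend on $n$.

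By Hartogs' lemma, $f(t_kz)\to a_n$ on the open set $E_n=\{u_n<0\}$, so these sets are disjoint. The definition of deficiency and the monotonicity of $T$ give
$$\delta(a_n,f)\le\frac1{2\pi}\int_0^{2\pi}u_n^-(re^{i\theta})\,d\theta\quad\text{for almost all }r\in[1,2].$$

Decompose $E_n$ into Whitney squares $W$, with
$\operatorname{diam}W\le\operatorname{dist}(W,\partial E_n)\le4\operatorname{diam}W$,
and keep those that meet $\{1\le|z|\le2\}$. Let $D(z_W,r_W)$ be the disc inscribed in $W$. Since $0\notin E_n$, we have $D(z_W,30r_W)\subset D(0,25)$. At the point $w$ of $\partial E_n$ nearest to $W$ we have $u_n(w)\ge0$. The mean value inequality on $D(w,5\operatorname{diam}W)$ therefore gives
$$\int_Wu_n^-\,dA\le Cr_W^2M(z_W,30r_W).$$

Let $\psi_W(r)$ be the contribution of $W$ to the circular mean above. It vanishes outside an interval of length $Cr_W$. Since $\alpha<1$, subadditivity and H\"older's inequality yield
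$$\delta(a_n,f)^\alpha\le\sum_{W\subset E_n}\int_1^2\psi_W^\alpha\,dr\le C\sum_{W\subset E_n}r_W^{1+\alpha}M(z_W,30r_W)^\alpha .$$
Sum over $n$ and apply Lemma \ref{strong} to $v(25z)/C(\lambda)$.
\end{proof}

\section{The extremal function}

\begin{lemma}\label{extremal}
There are a subharmonic function $v\ge0$ in $D(0,4)$ with $\sup v=1$, and a positive measure $\nu\ne0$ on a compact set $X\subset D(0,1/8)$, such that for $z\in X$:

{\rm(a)} if $r\le1$, then $v$ vanishes on a continuum joining $z$ to $\partial D(z,r)$ in $\oD(z,r)$;

{\rm(b)} $\nu(D(z,r))\le Cr^{1+\alpha}M(z,2r)^\alpha$ for all $r>0$;

{\rm(c)} $M(z,r)\le Cr^{1+\alpha}$ for all $r>0$.
\end{lemma}

\begin{proof}
Consider pairs $(v,K)$, where $0\le v\le1$ is subharmonic in $D(0,4)$ and vanishes on the relatively closed set $K$. We require that whenever $z\in K$ and $\oD(z,r)\subset D(0,4)$, a continuum in $K\cap\oD(z,r)$ joins $z$ to $\partial D(z,r)$.

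For a closed square $Q$ of side $\ell(Q)$, let $Q^*$ be the concentric disc of radius $32\ell(Q)$. Put $w(Q)=\ell(Q)^{1+\alpha}(\sup_{Q^*}v)^\alpha$ if $Q$ meets $K$, and $w(Q)=0$ otherwise. Let $Q_0=[-\frac1{16},\frac1{16}]^2$, so that $Q_0^*=D(0,4)$.

We claim that for every $N$ there is a pair such that $\sum w(Q)\ge\frac128^{-1-\alpha}$ for all partitions of $Q_0$ into dyadic squares of generation at most $N$.

Suppose that this fails for some $N$, which we may take large. Let $g$ be bounded and univalent in $\D$. Put $\Omega=g(\D)$ and $K=\C\setminus\Omega$, and let $v$ equal $\log(1/|g^{-1}|)$ in $\Omega$ and $0$ on $K$. By rescaling, every small square $Q$ near $\partial\Omega$ can be subdivided, through at most $N$ generations, so that the sum of the weights is at most $w(Q)/2$. Such a step does not increase $\sum w(Q)\ell(Q)^{-1/N}$.

Start from a finite cover of $\partial\Omega$ and repeat the step. For every small $s$ we obtain a cover by squares with $2^{-N}s\le\ell(Q)\le s$ and $\sum w(Q)\le Cs^{1/N}$. The discs $Q^*$ cover the points with $\varrho(z):=\operatorname{dist}(z,\partial\Omega)\le2^{-N}s$. Summing over dyadic $s$, we find with $\epsilon=1/(2N)$ that $\int_\Omega v^\alpha\varrho^{\alpha-1-\epsilon}dA<\infty$. By Koebe's theorem this implies
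$$\int_\D|g'(\zeta)|^{1+\alpha-\epsilon}(1-|\zeta|)^{2\alpha-1-\epsilon}\,dA<\infty .$$
Integral means increase with the radius, and $g$ was arbitrary. Hence $B(1+\alpha-\epsilon)\le2\alpha-\epsilon$. The chord from $(1+\alpha-\epsilon,2\alpha-\epsilon)$ to $(2,1)$ has slope less than $1$, so convexity gives $B(1+\alpha)<2\alpha$. This contradicts \eqref{alpha} and proves the claim.

Let $(v_N,K_N)$ be the pairs just found. Frostman's construction gives measures $\nu_N$ with mass at least $\frac128^{-1-\alpha}$ and with $\nu_N(Q)\le w(Q)$ up to generation $N$. In particular $\nu_N$ is carried by squares of generation $N$ that meet $K_N$. Along a subsequence, $\nu_N\to\nu$ weakly and $v_N\to v$ in $L^1_{\rm loc}$.

By Beurling's estimate, $v_N\le C\operatorname{dist}(\cdot,K_N)^{1/2}$ in $D(0,2)$. So $v$ vanishes there at all limit points of the sets $K_N$, and Hausdorff limits of continua give (a) on $\operatorname{supp}\nu$. Covering $D(z,r)$ by dyadic squares of side about $r/100$ and using Hartogs' lemma gives (b). In particular $v\not\equiv0$, and we divide $v$ by its supremum.

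For $r=2^{-k}\le1/8$ let $Y_r$ be the relatively open set of $z\in\operatorname{supp}\nu$ with $M(z,r)>r^{1+\alpha}$. Let $\{z_i\}$ be a maximal $r$-separated subset of $Y_r$. Applying \eqref{weak} to boundedly many subfamilies, we get $\sum M(z_i,2r)\le C$. Therefore
$$\nu(Y_r)\le Cr^{1+\alpha}\sum M(z_i,2r)^\alpha\le Cr^{1+\alpha}r^{-(1+\alpha)(1-\alpha)}=Cr^{\alpha(1+\alpha)} .$$
Remove from $\operatorname{supp}\nu$ the sets $Y_r$ with $r\le r_0$, where $r_0$ is small. What remains is a compact set $X$ of positive measure on which (c) holds. Restrict $\nu$ to $X$.
\end{proof}

We fix $v$, $\nu$ and $X$ from now on. By (b) and (c), for all discs,
\begin{equation}\label{frostman}
\nu(D(z,r))\le Cr^{d_0},\qquad d_0=(1+\alpha)^2 .
\end{equation}

\section{The covering}

Put
$$\kappa=\alpha/2,\qquad\gamma=1-(2+\kappa)\alpha,\qquad\eta=\alpha^2/16,\qquad d=d_0-4\eta .$$
Then $0<\gamma<1$, $1<d<d_0<2$ and $\gamma=2-d+4\eta$. Let $\sigma=\sigma(1)$ be the constant of Lemma \ref{surgery}. Fix a power $b$ of $2$ with $b\le\alpha/16$, and put $J_0=[-b,b)$.

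The {\em shadow} of a socket $(z,r,m)$ is the interval $\re z+rJ_0$. When a model is inserted into a socket, its shadows are transformed by the affine map of $J_0$ onto the shadow of that socket.

A {\em list} is a finite sequence of positive numbers $\delta_n$ with $\sum\delta_n^\alpha\le1$. Several models, with repetitions allowed, {\em realize} the list with constant $c$ if there are disjoint collections $S_n$ of their sockets such that the sockets of $S_n$ have strength at least $c\delta_n$ and their shadows cover $J_0$. The aim of this section is the following.

\begin{lemma}\label{main}
There are $H$ and $c>0$ such that every list is realized by $H$ models with constant $c$.
\end{lemma}

We first show that a thin set of lines may be ignored.

\begin{lemma}\label{repair}
There is $\epsilon_0>0$ with the following property. Let $\B$ be a finite family of intervals in $J_0$ with
\begin{equation}\label{thin}
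\sum_{I\in\B}|I|^\gamma\le\epsilon_0 .
\end{equation}
Then some model has disjoint collections of sockets, one for each $I\in\B$, such that the collection for $I$ consists of at least $6|I|^{\gamma-1}$ sockets of strength at least $|I|^{2+\kappa}$ with a common shadow containing $I$.
\end{lemma}

\begin{proof}
Order the intervals by their midpoints $x_I$. On the line $\re z=x_I$ take a segment of length $|I|^\gamma/(4\epsilon_0)$. Place each segment above the previous one, with a vertical gap equal to $1/\kappa$ times the distance between their lines. The total height is at most $1/4+2b/\kappa\le1/2$, so the union $\Gamma$ of the segments can be placed in $|\operatorname{Im}z|\le1/4$. Any two points of $\Gamma$ satisfy $|x-x'|\le\kappa|y-y'|$.

Let $q(z)=\re z^{1+\kappa}$ for $|\arg z|\le\pi/(2+2\kappa)$, and $q=0$ elsewhere. This function is subharmonic and vanishes where $x\le\kappa|y|$. Hence $\frac19\max_{\zeta\in\Gamma}q(z-\zeta)$ is subharmonic, is at most $1$ in $D(0,2)$, and vanishes on $\Gamma$. For this function $M(\zeta,r)\ge r^{1+\kappa}/9$ when $\zeta\in\Gamma$.

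Cut from the segment of $I$ as many pieces of length $5r$ as possible, where $r=C_1|I|$. Apply Lemma \ref{surgery} with the midpoints of the pieces as centres and with these radii $r$. If $C_1$ is large, the shadows contain $I$ and the strengths are at least $|I|^{2+\kappa}$. If $\epsilon_0$ is then small, there are at least $6|I|^{\gamma-1}$ pieces.
\end{proof}

We say that models {\em almost realize} a list if, for some finite family $\B$ as in \eqref{thin}, the definition above holds with the shadows of $S_n$ only required to cover
$$J_0\setminus\bigcup\{I\in\B:|I|^{2+\kappa}\ge\delta_n\}.$$

\begin{lemma}\label{complete}
Let $\mathcal L$ be the class of all lists, or the class of lists with equal terms. Suppose that every list in $\mathcal L$ with all terms at most $\delta_*$ is almost realized by $H_1$ models with constant $c_1\le1$. Then every list in $\mathcal L$ is realized by $H=2(H_1+\lceil\delta_*^{-\alpha}\rceil)$ models with the same constant $c_1$.
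\end{lemma}

\begin{proof}
We use induction on $\lfloor\log_2(1/\min\delta_n)\rfloor$. Give a trivial model to each term exceeding $\delta_*$, and almost realize the other terms. This takes at most $H/2$ models and leaves a family $\B$. The other $H/2$ models will come from copies of the model of Lemma \ref{repair}.

Fix $I\in\B$ and put $h=|I|^{2+\kappa}\le1/2$. Divide the terms $\delta_n\le h$ into as few groups as possible with $\sum\delta_n^\alpha\le h^\alpha$ in each group. All groups but one have sum greater than $h^\alpha/2$. So there are at most $3h^{-\alpha}=3|I|^{\gamma-1}$ groups.

After division by $h$, each group is a list in $\mathcal L$ to which the induction hypothesis applies. Assign to the group two sockets of the collection for $I$ in each of the $H/2$ copies. These $H$ sockets have the same shadow and strength at least $h$. Insert into them the $H$ models that realize the group. Each term $\delta_n\le h$ then receives sockets of strength at least $c_1\delta_n$ whose shadows cover $I$.
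\end{proof}

Next we need a projection lemma. For signed measures on $\oD(0,1/4)$ whose total variation satisfies a bound like \eqref{frostman}, define the Hilbert norm
$$\|\mu\|^2=\iint\big(|z-w|^{-1}+|z-w|^{-d}\big)\,d\mu(z)\,d\mu(w).$$
Let $\pi_\theta\mu$ be the image of $\mu$ under $z\mapsto\re(e^{-i\theta}z)$. Dyadic intervals are half-open.

\begin{lemma}\label{projection}
Given $c_0,C_0>0$, there are $c,\epsilon_1>0$ and a power $s_0\le b$ of $2$ with the following property. Let $\mu_1,\dots,\mu_n$ be positive measures with
$$\mu_1(\C)\ge c_0,\qquad\|\mu_1\|\le C_0,\qquad\sum\|\mu_{k+1}-\mu_k\|\le\epsilon_1 .$$
Then there are $\theta$, a dyadic interval $J\subset[-\frac12,\frac12)$ of length $s_0$, and a family $\B$ of dyadic subintervals of $J$ with $\sum_{\B}|I|^\gamma\le\epsilon_0s_0$, such that
$$\pi_\theta\mu_k(I)\ge c|I|$$
for all $k$ and all dyadic $I\subset J$ not contained in a member of $\B$.
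\end{lemma}

\begin{proof}
We have $\|\mu\|^2=\int|\hat\mu(\xi)|^2(c_1|\xi|^{-1}+c_2|\xi|^{d-2})\,dA(\xi)$ with $c_1,c_2>0$. In polar coordinates this shows that $\pi_\theta\mu$ has a density $g$ for almost all $\theta$, and that
$$\int_0^{2\pi}\Big(\int g^2\,dx+\iint\frac{|g(x)-g(y)|^2}{|x-y|^d}\,dx\,dy\Big)d\theta\le C\|\mu\|^2 .$$
Let $g_I$ be the mean of $g$ over a dyadic interval $I$, and let $\hat I$ be the parent of $I$. Since $|g_I-g_{\hat I}|^2\le C|I|^{-2}\iint_{\hat I\times\hat I}|g(x)-g(y)|^2$, the double integral above is at least $c\sum_I|I|^{2-d}|g_I-g_{\hat I}|^2$.

Let $g^k$ be the density of $\pi_\theta\mu_k$, let $g^0=0$, and put
$$\Delta(I)=\sum_k\big|(g^k-g^{k-1})_I-(g^k-g^{k-1})_{\hat I}\big| .$$
For $\epsilon_1\le1$, Minkowski's inequality gives $\int\sum_I|I|^{2-d}\Delta(I)^2\,d\theta\le C$. Choose $\theta$ and $J$ uniformly at random, and let $\B$ consist of the dyadic $I\subsetneq J$ with $\Delta(I)>|I|^\eta$. For these intervals $|I|^\gamma\le s_0^{2\eta}|I|^{2-d}\Delta(I)^2$. Thus
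$$\mathbb E\,s_0^{-1}\sum_\B|I|^\gamma\le Cs_0^{2\eta},\qquad\mathbb E\sum_{k\ge2}|g_J^k-g_J^{k-1}|\le C\epsilon_1 .$$
Also $\mathbb Eg_J^1\ge c_0$ and $\mathbb E(g_J^1)^2\le C$. So $g^1_J\ge c_0/2$ with probability bounded below independently of $s_0$ and $\epsilon_1$. If these two numbers are small, some outcome has $\sum_\B|I|^\gamma\le\epsilon_0s_0$ and $g_J^k\ge c_0/4$ for all $k$.

If $I\subset J$ lies in no member of $\B$, then $|g_I^k-g_J^k|\le\sum_{j\ge1}(2^{-j}s_0)^\eta\le c_0/8$ for small $s_0$.
\end{proof}

We shall use Lemma \ref{projection} twice in the following way. We choose disjoint discs $\oD(z_i,2r_i)\subset D(0,1/4)$ centred on $X$, and rotate everything so that $\theta=0$. Lemma \ref{surgery} turns these discs into sockets. It applies equally after each of the at most $1/s_0$ horizontal translations that carry $J$ onto the dyadic intervals tiling $J_0$. The translates of $\B$ together satisfy \eqref{thin}.

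Further, if finitely many intervals cover a set $2N$ times, they contain $N$ disjoint subfamilies covering it. Indeed, a minimal subcover contains each point at most twice, and we can remove such subcovers one after another.

So, to serve $N$ terms of comparable size, it is enough to reserve sockets of the right strength such that at least $cN$ of their shadows contain each point of $J$ outside the permitted members of $\B$. A bounded number of copies of the models then raises $cN$ to $2N$. In both cases below, $\delta_*$ is chosen after all the other constants.

\begin{proof}[Proof of Lemma \ref{main} for equal terms]
Let the list have $N\le\delta^{-\alpha}$ terms equal to $\delta\le\delta_*$. Put $A=2/\alpha-1$ and
$$\Lambda(z,r)=r\sup_{t\ge1}t^{-A}M(z,tr),\qquad z\in X .$$
For $t\ge1$, and for $z'\in X$ with $|z-z'|\le7r$, we have
\begin{gather}
t\Lambda(z,r)\le\Lambda(z,tr)\le t^{A+1}\Lambda(z,r),\qquad\Lambda(z',r)\le C\Lambda(z,r),\label{L1}\\
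\nu(D(z,r))\le Cr\Lambda(z,r)^\alpha.\label{L2}
\end{gather}
Define $r(z)$ by $\Lambda(z,r(z))=\delta$. Since $M\le1=M(z,5)$, we have $\delta\le r(z)\le C\delta^{\alpha/2}$. For the same reason there is $t\in[1,5/r(z)]$ with $t^{-A}r(z)M(z,tr(z))\ge\delta/2$.

Let $X_j$ be the set of $z$ for which the chosen $t$ lies in $[2^j,2^{j+1})$. For $z\in X_j$ put $s(z)=2^{j+1}r(z)\le10$. With $h_j=4^{j/\alpha}\delta$,
$$h_j\le s(z)M(z,s(z))\le\Lambda(z,s(z))\le Ch_j .$$

By Vitali's argument there are finitely many $z_i\in X_j$, with $s_i=s(z_i)$, such that the discs $\oD(z_i,2s_i)$ are disjoint and every $z\in X_j$ satisfies $|z-z_i|\le6s_i$ for some $i$. At most one $s_i$ exceeds $1/4$, so \eqref{weak} gives $\sum s_i\le Ch_j^{-\alpha}$.

If $z\in X_j$ and $|z-z_i|\le6s_i$, then $\Lambda(z,s_i)\le Ch_j$. By \eqref{L1} this forces $s(z)\ge cs_i$, that is, $r(z)\ge c2^{-j}s_i$. Such points are covered by $C4^j$ discs of radius $c2^{-j}s_i$ centred at some of them. By \eqref{L2} each of these discs has measure at most $C2^{-j}s_i\delta^\alpha$. Thus the outer measure of $X_j$ is at most
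$$C2^j\delta^\alpha\sum s_i\le C2^{-j}.$$
Hence it is at least $c$ for some $j\le C$. Fix this $j$.

Let $q_i$ be the $\nu$-measure of $D(z_i,7s_i)\setminus\bigcup_{i'<i}D(z_{i'},7s_{i'})$. Then
$$\sum q_i\ge c,\qquad q_i\le Cs_i\delta^\alpha,\qquad q_i\le Cs_i^{d_0}.$$
Also $s_i\le C\delta^{\alpha/2}$, and $\delta\le s_iM(z_i,s_i)\le Cs_i^{2+\alpha}$ by (c).

Let $\mu$ be the measure obtained by spreading $q_i$ uniformly over $D(z_i,b\sigma s_i/4)$. It satisfies \eqref{frostman}. Indeed, the indices with $s_i\le r$ contribute at most $\nu(D(z,9r))$ to $\mu(D(z,r))$. At most one other index contributes, and it gives at most $Cs_i^{d_0}(r/s_i)^2\le Cr^{d_0}$. So $\|\mu\|\le C$, and Lemma \ref{projection} applies to the single measure $\mu$.

Lemma \ref{surgery} turns the discs $\oD(z_i,2s_i)$ into sockets of strength at least $\sigma^2\delta$. Let $\ell$ be the largest power of $2$ not exceeding $s_0$ and all the numbers $b\sigma s_i/4$. Since $\kappa<\alpha$, we have $\ell^{2+\kappa}\ge\delta$ when $\delta_*$ is small.

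Suppose that $x\in J$ lies in no member of $\B$ of length at least $\ell$. Then the dyadic interval $I\ni x$ of length $\ell$ has $\pi_0\mu(I)\ge c\ell$. The index $i$ contributes at most $Cq_i\ell/s_i\le C\ell\delta^\alpha$ to this, and contributes only if its shadow contains $x$. So at least $c\delta^{-\alpha}\ge cN$ shadows contain $x$. The list is thus almost realized with fixed constants, and Lemma \ref{complete} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main} in general]
Let $H_0,c_*$ be the constants just obtained for equal terms. Take a list with terms at most $\delta_*$, and let $N_k$ of them lie in $(2^{-k-1},2^{-k}]$. Here $k$ runs over a finite range starting at $k_0$, which is large when $\delta_*$ is small, and $\sum N_k2^{-k\alpha}\le2$.

Let $\ell_k$ be the largest power of $2$ not exceeding $2^{-k\alpha/2}$, and put
$$r_k=\frac{4\ell_k}{b\sigma},\qquad p_k=\beta\,(N_k2^{-k\alpha}+\ell_k^\eta),$$
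where $\beta$ is a small constant. Then $\sum p_k\le C\beta$.

Consider the grid of half-open dyadic squares of side $\ell_k$. Two squares are neighbours if their distance is at most $5r_k$. Each square has the same number $L$ of neighbours, counting itself, and $L$ does not depend on $k$. Mark the squares independently with probability $p_k$.

Let $\xi_k$ be the indicator of the union of the marked squares that have no other marked neighbour. Let $\upsilon_k$ be the indicator of the union of the squares with no marked neighbour at all. Their expectations are the constants $x_k=p_k(1-p_k)^{L-1}$ and $y_k=(1-p_k)^L$. Choose $\beta$ so that $\prod y_k\ge1/2$; then $x_k\ge p_k/2$. Define successively
$$\nu_{k_0}=\nu,\qquad\mu_k=\xi_k\nu_k/x_k,\qquad\nu_{k+1}=\upsilon_k\nu_k/y_k,$$
so that $\nu_k\le2\nu$.

The values of $\xi_k$ at points more than $C\ell_k$ apart are independent, and the same holds for $\upsilon_k$. So, for fixed $\nu_k$, \eqref{frostman} gives
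$$\mathbb E\big(\|(\xi_k-x_k)\nu_k\|^2+\|(\upsilon_k-y_k)\nu_k\|^2\big)\le C\iint_{|z-w|\le C\ell_k}\frac{d\nu\,d\nu}{|z-w|^d}\le C\ell_k^{4\eta}.$$
At each step fix a marking for which this bound holds. Then
$$\|\nu_{k+1}-\nu_k\|\le C\ell_k^{2\eta},\qquad\|\mu_k-\nu_k\|\le C\ell_k^{2\eta}/p_k\le C\ell_k^\eta .$$
For large $k_0$, Lemma \ref{projection} therefore applies to the sequence $\nu,\mu_{k_0},\mu_{k_0+1},\dots$. This gives one direction and one family $\B$ for all $k$.

In each square $Q$ of the $k$th grid with $\mu_k(Q)>0$, choose a point $z_Q\in X$. Such a square is at distance more than $5r_{k'}$ from every other marked square of every level $k'\le k$. Hence the discs $\oD(z_Q,2r_k)$, over all $Q$ and $k$, are disjoint. Lemma \ref{surgery} turns them into sockets, of strengths $h_Q$ say. By (b),
$$\mu_k(Q)\le4\nu(Q)/p_k\le C\ell_kh_Q^\alpha/p_k .$$

Take $H_0$ copies of this model. If $N_Q=\lfloor(2^kh_Q)^\alpha\rfloor\ge1$, insert into the copies of the socket of $Q$ the $H_0$ models that realize the list of $N_Q$ terms equal to $2^{-k}/h_Q$. The shadow of $Q$ is then covered $N_Q$ times by shadows of sockets of strength at least $c_*2^{-k}$.

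For large $k_0$ we have $\ell_k\le s_0$ and $\ell_k^{2+\kappa}\ge2^{-k}$. Suppose that $x\in J$ lies in no member of $\B$ of length at least $\ell_k$. Let $I\ni x$ be dyadic of length $\ell_k$, so that $\pi_0\mu_k(I)\ge c\ell_k$. At most $C/\ell_k$ squares $Q$ contribute to $\pi_0\mu_k(I)$, and their shadows contain $x$ because $b\sigma r_k=4\ell_k$. For these squares $\sum h_Q^\alpha\ge cp_k$. Hence
$$\sum N_Q\ge c\beta\,(N_k+2^{k\alpha}\ell_k^\eta)-C/\ell_k\ge c\beta N_k$$
for large $k_0$, since $2^{k\alpha}\ge\ell_k^{-2}/4$. The list is almost realized with fixed constants, and Lemma \ref{complete} finishes the proof.
\end{proof}

\section{The example}

We prove (ii). Write $z=e^\zeta$, $\zeta=x+iy$, $|y|\le\pi$. Sockets and shadows now refer to the variable $\zeta$, and $c,C$ may depend on $\rho$. Start with the subharmonic function
$$V_0=e^{\rho x}\cos\rho y\quad\text{for }|y|\le\pi/(2\rho),\qquad V_0=0\quad\text{elsewhere}.$$
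Let $R_0=\{|x|<1,\ 0<y<\pi\}$. Let $R_l$ be its translate by $l$ for even $l$, and the mirror image of that translate in the real axis for odd $l$. These rectangles are disjoint.

Since $\rho>1/2$, the part of $R_0$ where $y>\pi/(2\rho)$ is a nondegenerate rectangle. For small $t$ we can place in it finitely many disjoint discs $\oD(w_i,3t)$ such that the intervals $\re w_i+tJ_0$ cover $[-\frac12,\frac12]$ and each of these intervals occurs $H$ times. A number of horizontal rows independent of $t$ suffices for this.

Solve the Dirichlet problem in $R_0\setminus\bigcup\oD(w_i,2t)$ with data $V_0$ on $\partial R_0$ and $0$ on the circles, and extend the solution by $0$ into the discs. It majorizes $V_0$ and is positive on the circles $\partial D(w_i,3t)$. In $D(w_i,3t)$ take its maximum with $m\log^+(|\zeta-w_i|/t)$, where $m>0$ is small. This creates sockets $(w_i,t,m)$.

Transfer the result to each $R_l$, $l\ge1$, multiplied by $e^{\rho l}$, and keep $V_0$ elsewhere. We obtain a nonnegative subharmonic function of $z\in\C$.

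For every $N$ fix $H$ models that realize $(\delta_1,\dots,\delta_N)$, as in Lemma \ref{main}. In $R_l$ insert the models for $N=N(l)$ into each group of $H$ sockets with a common shadow. For each $n\le N(l)$ this gives a separate collection of sockets $(\zeta_j,r_j,e^{\rho l}m_j)$ in $R_l$ with
$$r_jm_j\ge c\,\delta_n,$$
whose shadows cover $[l-\frac12,l+\frac12]$. Write $n(j)=n$ for these sockets.

The number of sockets in $R_l$ and the values $r_j,m_j$ depend only on $N(l)$. Let $N(l)\to\infty$ so slowly that this number, $1/r_j$, $1/m_j$ and $|a_{n(j)}|$ are all at most $l$. We allow $N(l)=0$ for small $l$.

In all these sockets replace $\log^+$ by $\log$. The resulting function $U$ is subharmonic in $\C$, and $U(z)\le C(1+|z|^\rho)$.

Let $\chi_j$ be a cutoff function equal to $1$ on $D(\zeta_j,\frac32r_j)$ and supported in $D(\zeta_j,2r_j)$, with $0\le\chi_j\le1$ and gradient at most $C/r_j$. Put $\Phi=\sum a_{n(j)}\chi_j$. On the support of $\bar\partial\chi_j$ we have $U\ge e^{\rho l}m_j\log\frac32$. By conformal invariance of the Dirichlet integral,
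$$\int_\C|\bar\partial\Phi|^2e^{-2U}dA\le C\sum_ll^3\exp(-ce^{\rho l}/l)<\infty .$$
H\"ormander's theorem \cite[Theorem 4.4.2]{H} now gives $g$ with $\bar\partial g=\bar\partial\Phi$ and
$$\int_\C|g|^2e^{-2U}(1+|z|^2)^{-2}dA<\infty .$$
The function $f=\Phi-g$ is entire. The mean value inequality on discs of radius $1$ shows that $T(r,f)\le Cr^\rho$ for large $r$, where $C$ depends only on $\rho$.

On $D(\zeta_j,r_j/2)$ we have $f-a_{n(j)}=-g$ and $U\le-e^{\rho l}m_j\log2$. So on $D(\zeta_j,r_j/4)$ the mean value inequality gives
$$|f-a_{n(j)}|^2\le C_f\,l^2e^{Cl}\exp(-2e^{\rho l}m_j\log2).$$
Since $m_j\ge1/l$, it follows that $\log|f-a_{n(j)}|\le-\frac12e^{\rho l}m_j$ there, for all large $l$.

Fix $n$ and let $x$ be large, with $|x-l|\le1/2$. Then $x$ lies in the shadow of a socket in $R_l$ with $n(j)=n$. The line $\re\zeta=x$ meets $D(\zeta_j,r_j/4)$ in a segment of length at least $r_j/4$. Hence
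$$m(e^x,a_n,f)\ge c\,e^{\rho l}r_jm_j\ge c\,\delta_ne^{\rho x}.$$
By the first main theorem $f$ has order exactly $\rho$, and $\delta(a_n,f)\ge c(\rho)\delta_n$ for all $n$. This proves (ii). The equivalence of {\bf A} and {\bf B} follows from (i) and (ii).

\end{document}
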